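\documentclass{amsart}
\usepackage{amssymb,amsmath}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\pd}{\partial}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cH}{\mathcal H}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\sw}{\mathsf w}
\newcommand{\sm}{\mathsf m}
\newcommand{\bb}{\mathsf b}
\newcommand{\bx}{\mathbf x}
\newcommand{\be}{\mathbf e}
\newcommand{\ep}{\epsilon}
\newcommand{\ve}{\varepsilon}
\newcommand{\br}[1]{\langle #1\rangle}

\begin{document}

\title[Non-uniqueness for the Prandtl equations]{On the non-uniqueness of smooth solutions to the Prandtl equations in three space dimensions}
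\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{three-dimensional Prandtl equations, non-uniqueness, shear flow, transient instability, inverse cascade.}

\begin{abstract}
We prove that smooth solutions of the three dimensional Prandtl equations are not determined by their data. There is no force, the outer flow is constant, and the initial datum can be a real analytic shear flow. Besides the shear solution, the problem then has a continuum of solutions which are $C^\infty$ up to the initial time and up to the wall, and which approach the outer flow exponentially. The branching occurs at a non-degenerate zero of the vorticity, and such a zero appears in finite time for an open set of shear data. The new solutions are built from an infinite sequence of waves. Each wave is unstable only for a short time, and excites a longer wave before viscosity damps it.
\end{abstract}

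\maketitle
\tableofcontents

\section{Introduction}

The Prandtl equations describe a slightly viscous incompressible fluid in the thin layer next to a no-slip wall. They are used to predict the flow in this layer from its initial state and from the outer flow, so a basic question is whether they determine it. For a uniform outer flow $(U_0,V_0)$ in three dimensions they read
\begin{equation}\label{pr}
\begin{cases}
(\pd_t+u\pd_x+v\pd_y+w\pd_z-\pd_z^2)(u,v)=0,\\
\pd_xu+\pd_yv+\pd_zw=0,\\
(u,v,w)|_{z=0}=0,\qquad \lim\limits_{z\to+\infty}(u,v)=(U_0,V_0),
\end{cases}
\end{equation}
where $t>0$, $\bx=(x,y)\in\T^2$ and $z>0$.

Local existence and uniqueness are known for analytic data \cite{SC}, and more generally in the Gevrey class $2$, by Dietert and G\'erard-Varet \cite{DG} in two dimensions and by Li, Masmoudi and Yang \cite{LMY} in three. In two dimensions finite smoothness suffices under Oleinik's monotonicity condition \cite{OS,AWXY,MW}. The three dimensional problem was raised by Oleinik and Samokhin \cite{OS}. It is solved in \cite{LWY1} for monotone flows whose direction does not depend on $z$.

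Without such structure the equations are unstable at high frequencies. G\'erard-Varet and Dormy \cite{GD} found that a non-degenerate critical point of a shear flow makes the frequency $k$ grow at a rate of order $\sqrt k$. De Anna and Kortum related this mode to the harmonic oscillator \cite{DK1}, and proved non-existence for the linearized equation with Gevrey data \cite{DK2}. The instability excludes Lipschitz dependence on the data for the nonlinear equation \cite{GN,GuoN}. Liu, Wang and Yang \cite{LWY} showed that in three dimensions it is present whenever the direction of the shear varies with $z$, and they deduced linear ill-posedness and the failure of Lipschitz well-posedness for \eqref{pr}.

These results leave open whether two smooth solutions with the same data coincide. Instability alone does not decide this: the backward heat equation is far more unstable, and its smooth solutions are unique. Non-uniqueness for the Prandtl equations has been obtained by convex integration, for H\"older continuous weak solutions by Luo and Xin \cite{LX} and for generalized weak solutions in \cite{BMT}. As far as we know, there was no example with classical solutions. In this paper we show that uniqueness for \eqref{pr} fails in $C^\infty$, even for real analytic shear data.

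The mechanism is the following. Near a non-degenerate zero of its vorticity, placed at $t=0$ and $z=z_0$, a shear flow $(U,V)$ can be normalized so that
\[
U_z\approx\zeta^2+2t,\qquad V_z\approx\zeta,\qquad \zeta=z-z_0.
\]
As in \cite{LWY}, a wave with wave vector $k(1,-2\theta)$ sees the profile $U-2\theta V$. This profile has two critical points, one of which starts at $z_0$. They merge and disappear at the time $\theta^2/2$. So the wave is amplified by a large but finite factor, and is then damped. Two such waves with nearby wave vectors leave behind a small source, at the difference of the wave vectors and close to $(0,z_0)$. This is exactly where a longer wave with a larger angle $\theta$ can be excited. Repeating the step gives a cascade which comes from infinite frequency at $t=0$. The amplification compensates for the squaring of the amplitude at each step, and therefore the amplitudes can decay faster than every power of the frequency.

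Transfer from high to low frequencies through a quadratic term underlies convex integration, and also the non-uniqueness results \cite{CP,CDP} for the Navier--Stokes equations. The solutions in \cite{CP,CDP} are unbounded near the branching time. Smooth counterexamples to Holmgren's theorem for certain analytic nonlinear systems go back to M\'etivier \cite{Met}. From earlier work on the Prandtl equations we use the unstable mode of \cite{GD,DK1}, the choice of oblique wave vectors in \cite{LWY}, and a Crocco transformation whose linearization appears in the appendix of \cite{LWY}.

Section 2 states the results. Section 3 gives matching upper and lower bounds for the transient growth. Section 4 computes the interaction of two waves and constructs an approximate cascade, which is corrected to an exact solution in Section 5. Two auxiliary lemmas are proved in the Appendix.

\section{Main results}

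Throughout, $\T^2$ is any flat torus. Let $(U,V)(t,z)$ solve
\begin{equation}\label{shear}
(\pd_t-\pd_z^2)(U,V)=0,\qquad (U,V)|_{z=0}=0,\qquad (U,V)|_{t=0}=(U_s,V_s).
\end{equation}
Then $(U,V,0)$ solves \eqref{pr}, with $(U_0,V_0)=(U_s,V_s)(+\infty)$. We assume that for some $\alpha,z_0,c>0$:
\begin{itemize}
\item[(H1)] the odd extensions of $U_s,V_s$ are smooth, and $|\pd_z^j(U_s,V_s)|\le C_je^{-\alpha z}$ for all $j\ge1$;
\item[(H2)] $U_s'(z_0)=V_s'(z_0)=0$, $V_s''(z_0)\ne0$, and $U_s'(z)\ge ce^{-\alpha z}\min\{1,(z-z_0)^2\}$ for $z\ge0$.
\end{itemize}
A real analytic example, with $\alpha=2$ and $\tanh z_0=\frac12$, is
\[
U_s=\tfrac15\tanh^5z-\tfrac16\tanh^3z+\tfrac1{16}\tanh z,\qquad V_s=\tfrac13\tanh^3z-\tfrac14\tanh z .
\]

\begin{theorem}\label{thm1}
Assume {\rm(H1)} and {\rm(H2)}. There are $T>0$ and a real solution $(u,v,w)\in C^\infty([0,T]\times\T^2\times[0,\infty))$ of \eqref{pr} with the following properties.

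i) For every derivative $\pd^\kappa$ in $(t,x,y,z)$ and every $p\ge0$,
\begin{equation}\label{flat}
|\pd^\kappa(u-U,v-V)|\le C_{\kappa,p}\,t^pe^{-\alpha z}.
\end{equation}
In particular $(u,v)|_{t=0}=(U_s,V_s)$.

ii) There are arbitrarily small $t>0$ at which $(u,v)$ depends on $(x,y)$.

Consequently, the horizontal translates of $(u,v,w)$ form a continuum of distinct smooth solutions with the same initial and boundary data.
\end{theorem}

Condition (H2) describes an event which is stable under perturbation. Equip the space of pairs satisfying (H1) with the norm $\sup_z e^{\alpha z}(|U_s'|+|V_s'|)$.

\begin{theorem}\label{thm2}
For every $(U_s,V_s)$ in a non-empty open subset of this space, there are $0<t_0<T$ and a solution of \eqref{pr} in $C^\infty([0,T]\times\T^2\times[0,\infty))$ which equals the shear flow $(U,V,0)$ on $[0,t_0]$ and on no larger interval.
\end{theorem}

\begin{remark}
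Under {\rm(H2)}, $U_s$ is strictly increasing and $U_z>0$ for $t>0$. The proof does use the zero of $U_s'$, and it uses both tangential variables. It does not decide uniqueness when $U_s'>0$ everywhere, or in two dimensions.
\end{remark}

The equations are invariant under the scaling $(t,\bx,z)\mapsto(\alpha^2t,\alpha^2\bx,\alpha z)$, and under any invertible linear map applied to both $\bx$ and $(u,v)$. So we assume from now on that
\[
\alpha=1,\qquad U_s'''(z_0)=2,\qquad V_s''(z_0)=1.
\]
Constants $C,c>0$ without subscripts, \emph{including those in exponents}, depend only on the shear flow and the torus. We write $\zeta=z-z_0$ and $\br{\xi}=(1+|\xi|^2)^{1/2}$, and we always take $t\le1$.

\section{Linear instability}

\subsection{The equations in Crocco variables}

Put
\[
\beta=U_{zz}/U_z,\qquad \gamma=V_{zz}-\beta V_z .
\]
Both vanish at $z=0$. The heat kernel formula and Taylor's formula give
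\begin{equation}\label{bg}
\begin{gathered}
U_z\asymp e^{-z}\min\{1,t+\zeta^2\},\\
U_z=\zeta^2+2t+O(|\zeta|^3+t^{3/2}),\qquad V_z=\zeta+O(\zeta^2+t).
\end{gathered}
\end{equation}
The expansions may be differentiated, and all derivatives of $U,V$ are $O(e^{-z})$. Hence
\begin{equation}\label{coef}
|\pd_z^j\beta|\le C_j\min\{1,t+\zeta^2\}^{-(j+1)/2},\qquad |\pd_z^j\gamma|\le C_jt^{-j/2}e^{-z}.
\end{equation}

We use as normal variable the number $Z$ defined by $u=U(t,Z)$. Let $f=(h,q)(t,\bx,Z)$ be smooth, with $a=1+h\in[\frac12,2]$, and suppose that
\begin{equation}\label{cr}
\begin{cases}
h_t+Uh_x+(V+q)h_y-aq_y=a^2\pd_Z\big(h_Z+\beta(a-a^{-1})\big),\\
q_t+Uq_x+(V+q)q_y=a^2q_{ZZ}+(a^2-1)(\gamma-\beta q_Z),\\
h_Z=q=0\quad\text{at }Z=0,
\end{cases}
\end{equation}
where $U,V,\beta,\gamma$ are evaluated at $(t,Z)$. Set $\Omega=\beta(a^2-1)+ah_Z$ and
\begin{equation}\label{back}
z=\int_0^Z\frac{dZ'}{a},\quad u=U,\quad v=V+q,\quad w=(\pd_t+u\pd_x+v\pd_y+\Omega\pd_Z)z .
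\end{equation}
Then $\pd_z=a\pd_Z$, and the vector field in \eqref{back} is the material derivative. The first equation of \eqref{cr} says that $(1/a)_t+(u/a)_x+(v/a)_y+(\Omega/a)_Z=0$, which is the divergence free condition. The equation for $u$ holds by the choice of $\Omega$, and the equation for $v$ is the second line of \eqref{cr}. Also $u=v=w=0$ at $Z=0$. So it suffices to find a nonzero decaying solution of \eqref{cr} which is flat at $t=0$.

From now on we write $z$ for $Z$. With $L=\pd_t+U\pd_x+V\pd_y-\pd_z^2$, the system \eqref{cr} is $\cL f=\cN(f)$, where
\begin{equation}\label{LN}
\begin{split}
\cL f&=\big(Lh-2(\beta h)_z-q_y,\ Lq-2\gamma h\big),\\
\cN(f)&=-q\pd_yf+\begin{pmatrix}hq_y+(2h+h^2)(h_{zz}+\beta h_z)+\beta_z(3h^2+h^3)\\ (2h+h^2)(q_{zz}-\beta q_z)+\gamma h^2\end{pmatrix}.
\end{split}
\end{equation}
On the Fourier mode $e^{i\xi\cdot\bx}$, $\xi=(k,l)$, the operator $\cL$ becomes an operator $\cL_\xi$, in which $L=\pd_t+iW-\pd_z^2$ and $W=kU+lV$. Note that
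\begin{equation}\label{Wzz}
W_{zz}=\beta W_z+l\gamma .
\end{equation}
With $L^*=-\pd_t+iW-\pd_z^2$, the adjoint problem for the bilinear pairing is
\begin{equation}\label{adj}
L^*\Psi+2\beta\Psi_z=2\gamma\Phi,\qquad L^*\Phi=il\Psi,\qquad \Psi_z|_{z=0}=\Phi|_{z=0}=0 .
\end{equation}

For a single mode let
\[
\|f\|_\phi=\int_0^\infty e^{\phi}\big(|h|+\br l^{1/2}|q|\big)dz .
\]
If $\cL_\xi f=0$ and $\phi=\phi(z)$ has Lipschitz constant $\lambda$, then
\begin{equation}\label{crude}
\|f(t)\|_\phi\le Ce^{C(\br l^{1/2}+\lambda^2)(t-s)}\|f(s)\|_\phi,\qquad 0<s\le t .
\end{equation}
Indeed, $|h|_t\le|h|_{zz}+2(\beta|h|)_z+|lq|$ and $|q|_t\le|q|_{zz}+2|\gamma h|$. Integrate these against $e^\phi$, after mollifying the even extension of $\phi$ at scale $1/\lambda$, and use $\lambda\int_s^t\|\beta\|_\infty\le C\lambda\sqrt{t-s}$.

We also use the spaces
\begin{gather*}
\cH=\{(h,q)\in H^2\times H^3:\ h_z=q=q_{zz}=0\text{ at }z=0\},\\
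\cX=C_t\cH\cap L^2_t(H^3\times H^4),\qquad \cY=L^2_t\big(H^1\times(H^2\cap H^1_0)\big).
\end{gather*}
For $t$ bounded away from zero, $\cN$ maps Fourier polynomials with coefficients in $\cX$ to those with coefficients in $\cY$. Given a weight $E(t,z)$, we define the norms of $\cH(E),\cX(E),\cY(E)$ by multiplying each derivative $\pd_z^jf$ by $E$, and adding the norm of $Ef$ in $L^1_z$, $L^\infty_tL^1_z$, $L^1_tL^1_z$ respectively. The next two lemmas are proved in the Appendix. The second is a version of the hypoelliptic estimate for Kolmogorov equations, cf. \cite{Bou}.

\begin{lemma}\label{par}
Let $M\ge2$, $E=e^\phi$ and $|\xi|+|\phi_t|+|\phi_z|\le M$. On an interval $[t_0,t_1]\subset[1/M,1]$,
\[
\|f\|_{\cX(E)}\le M^C\big(\|f(t_0)\|_{\cH(E)}+\|\cL_\xi f\|_{\cY(E)}+\|Ef\|_{L^\infty_tL^1_z}\big).
\]
The first term on the right can be omitted if the left side is restricted to $t\ge t_0+1/M$.
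\end{lemma}

\begin{lemma}\label{avg}
Let $g$ be a function on $[t_0,t_1]\times D$ with values in a finite dimensional Hilbert space, where $D$ is an interval with $\lambda|D|^3\ge10^3$. Suppose that
\[
g_t+i\mathsf W(t,z)g=\pd_zF_1+\mathsf AF_2,
\]
where $\mathsf W$ and the constant operator $\mathsf A$ are self-adjoint, and $\lambda\le\pd_z\mathsf W\le\kappa\lambda$. Then, with $L^2$ norms over $D$ or $[t_0,t_1]\times D$,
\[
\lambda^{2/3}\|g\|^2\le C\kappa^2\big(\|g(t_0)\|^2+\|g(t_1)\|^2+\|g_z\|^2+\|F_1\|^2+\|\mathsf Ag\|\|F_2\|\big).
\]
The same holds if $\lambda\le-\pd_z\mathsf W\le\kappa\lambda$.
\end{lemma}

\subsection{The transient instability}

Fix $\omega\ge1$ and let $\theta>0$ be small. The symbol $o(1)$ refers to $\theta\to0$ with $\omega$ fixed. Put $\delta=\frac1{100}$ and
\begin{equation}\label{param}
\begin{gathered}
G=\omega\log\tfrac1\theta,\quad k_*=\tfrac{25}2G^2\theta^{-5},\quad \xi_*=(k_*,-2\theta k_*),\quad \mu=5G\theta^{-2},\quad t_*=\tfrac12\theta^2,\\
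d(t)=(\theta^2-2t)_+^{1/2},\quad \sigma=\sqrt{k_*d/2},\quad \Sigma(t)=\int_0^t\sigma=G\big(1-(d/\theta)^{5/2}\big).
\end{gathered}
\end{equation}
We say that $\xi$ has \emph{type} $Q\in\mathbb Z\setminus\{0\}$ if $|\xi-Q\xi_*|\le|Q|\theta^{-7/2}$. In this case we put $r=|l|^{-1/4}$. Thus $r^{-2}=(1+o(1))\sqrt{|Q|}\,\mu$ and $|Q|^{1/4}r/\theta\asymp G^{-1/2}$. By \eqref{bg}, for $|\zeta|\le\theta^{1/2}$ and $t\le2t_*$,
\begin{equation}\label{Wz}
W_z=Qk_*\big[(\zeta-\theta)^2-(\theta^2-2t)+O\big(\theta^{1/2}(\theta^2+\zeta^2)\big)\big],
\end{equation}
and similarly for $W_{zz}$. So for $t<t_*$ the critical points of $W$ are close to $\zeta_\pm=\theta\pm d(t)$. Since $|V_z|/U_z\le(8t)^{-1/2}+C$, we also have
\begin{equation}\label{stable}
W_z/k\asymp U_z\qquad\text{for }t\ge\tfrac32t_* .
\end{equation}

For any $\xi$ we define the \emph{dipole solution} $f^\xi$ of $\cL_\xi f=0$ as follows. Let $q^0$ solve $Lq^0=0$, $q^0|_{z=0}=0$, with initial value minus the derivative of the Dirac mass at $z_0$. Then $f^\xi$ is the sum of $(0,q^0)$ and of the Duhamel integral from $t=0$ with source $(ilq^0,0)$. Every solution of \eqref{adj} on $(0,t]$ with at most exponential growth in $z$ satisfies
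\begin{equation}\label{dual}
\int f^\xi(t)\cdot(\Psi,\Phi)(t)\,dz=\Phi_z(0,z_0).
\end{equation}
If $\xi$ has type $1$, then $|W(t,z)-W(t,z_0)|\le Cr^{-2}$ for $|\zeta|\le r$, $t\le r^2$. Let $|\phi'|\le1/r$ and $\phi(z_0)\le C$. The interior gradient estimate for $L^*$ gives $\|e^\phi q^0\|_{L^1}\le Ct^{-1/2}$ for $t\le r^2$. By \eqref{crude}, $f^\xi=(h,q)$ then satisfies, for every fixed $R_0$,
\begin{equation}\label{early}
\|f^\xi(t)\|_\phi\le C_{R_0}r^{-2}t^{-1/2},\qquad \|h(t)\|_{L^1}\le C_{R_0}r^{-4}t^{1/2},\qquad t\le R_0r^2 .
\end{equation}

Finally, let
\[
\varrho(z)=\min\{1,|\zeta|\},\qquad \varrho_\theta(t,z)=\min\big\{1,\ |\zeta|+\theta\mu(t-\tfrac32t_*)_+\big\}.
\]
Thus $\varrho_\theta=\varrho$ for $t\le\frac32t_*$, and $\varrho_\theta\equiv1$ for $t\ge\theta$.

\begin{prop}\label{lin}
Let $\theta$ be small, depending on $\omega$. There is a function $\Sigma^+$ with
\[
\Sigma^+(0)=0,\qquad 0\le\pd_t\Sigma^+\le C\mu,\qquad \Sigma\le\Sigma^+\le\Sigma+\delta\log\tfrac1\theta,
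\]
such that the following holds whenever $\xi$ has type $Q$ and $\cL_\xi f=0$.

i) If $\phi=\phi(z)$, $|\phi'|\le3|Q|^{1/4}/\theta$ and $0<s\le t\le2t_*$, then
\[
\|f(t)\|_\phi\le\theta^{-\delta}e^{\sqrt{|Q|}(\Sigma^+(t)-\Sigma^+(s))}\|f(s)\|_\phi .
\]

ii) If $\phi=|Q|^{1/4}\theta^{-1}\varrho_\theta+\kappa\varrho+3z$ with $0\le\kappa\le|Q|^{1/4}/\theta$, and $0<s\le t\le1$, then
\[
\|f(t)\|_{\phi(t)}\le|\xi|^Ce^{\sqrt{|Q|}(\Sigma^+(t)-\Sigma^+(s))}\|f(s)\|_{\phi(s)} .
\]

iii) Let $Q=1$ and $f^\xi=(h,q)$. Then $\|f^\xi(t)\|_0\le\theta^{-3-3\delta}e^{\Sigma(t)}$ for $r^2\le t\le2t_*$. For some $t_1\in[0.95t_*,t_*]$,
\[
\|f^\xi(t_1)\|_0\ge e^G,\qquad \|(h,r^{-2}q)(t_1)\|_{L^2}\ge\theta^{-7/2+\delta}e^G .
\]
\end{prop}

\subsection{Approximate solutions of the adjoint problem}

Fix a small $\ep>0$. Let $\xi$ have type $1$ and $t\le(1-\ep/2)t_*$. For each sign put
\[
Y=\zeta-\zeta_\pm,\qquad p=\pm\frac1{3d},\qquad \lambda=\lambda_\pm=\sqrt{\pm ik_*d},\quad \Re\lambda=\sigma,
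\]
and define
\begin{equation}\label{modes}
\psi_\pm=\Big(1-pY-\frac{p\lambda}6Y^3\Big)e^{-\lambda Y^2/2},\qquad
\Psi_\pm=-i\lambda\Big(2-\frac{p\lambda}3Y^3\Big)e^{-\lambda Y^2/2}.
\end{equation}
The terms containing $p$ are needed because the Gaussian alone is orthogonal to the dipole.

The main term of \eqref{Wz} is $\widetilde W'$, where $i\widetilde W=\lambda^2(Y^2+pY^3)$, and we have $\zeta_\pm'=-3p$. Let $\mathsf L=\lambda+i\widetilde W-\pd_Y^2-3p\pd_Y$. For a polynomial $P$,
\[
\mathsf L(Pe^{-\lambda Y^2/2})=\big[2\lambda P+2\lambda YP'-P''+p\big((\lambda^2Y^3+3\lambda Y)P-3P'\big)\big]e^{-\lambda Y^2/2}.
\]
It follows that, up to terms with the factor $p^2$,
\begin{equation}\label{ident}
\mathsf L\psi_\pm=i\Psi_\pm,\qquad \mathsf L\Psi_\pm=2\widetilde W''\psi_\pm,\qquad \pd_Y\Psi_\pm=-\widetilde W'\psi_\pm .
\end{equation}
By \eqref{Wzz}, the system \eqref{adj} with $\Phi=l\psi$ is
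\[
L^*\psi=i\Psi,\qquad L^*\Psi=2W_{zz}\psi-2\beta(\Psi_z+W_z\psi).
\]
Cut the functions \eqref{modes} off smoothly at $|Y|\sim\theta$. For a solution of $\cL_\xi f=0$ set
\[
X_\pm=r^2\int(\Psi_\pm h+l\psi_\pm q)\,dz,\qquad X=|X_+|+|X_-| .
\]
In units of length $r$ and time $r^2$, $|\lambda|$ is comparable to $1$, while $p^2$ and the time derivatives of $\lambda,p$ are $O(G^{-1})$, with constants depending on $\ep$. The errors from \eqref{Wz} and from the cutoff are smaller still. Hence \eqref{ident} and $|\beta|\le Ct^{-1/2}$ give
\begin{equation}\label{Xdot}
\big|X_\pm'-\big(\lambda_\pm-iW(t,z_0+\zeta_\pm)\big)X_\pm\big|\le \frac{C_\ep}{Gr^2}\big(\|f\|_0+rt^{-1/2}\|h\|_{L^1}\big).
\end{equation}
The next lemma shows that there is no other growing mode.

\begin{lemma}\label{step}
There is $C_\ep$ such that for every $\tau\ge2$ the following holds if $R_0$ is large and $\theta$ is small. Let $\xi$, $f$, $\phi$ be as in Proposition \ref{lin} i). Let $R_0r^2\le s\le2t_*$, $|s-t_*|\ge\ep t_*$ and $s'=s+\tau r^2$. Then
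\begin{equation}\label{step1}
\|f(s')\|_\phi\le C_\ep\tau e^{\sqrt{|Q|}\sigma(s)\tau r^2}\|f(s)\|_\phi .
\end{equation}
If moreover $Q=1$ and $s<t_*$, then
\begin{equation}\label{step2}
\|f(s')\|_0\le C_\ep\tau\|f(s)\|_0+C_\ep e^{\sigma(s)\tau r^2}X(s).
\end{equation}
\end{lemma}

\begin{proof}
By duality, consider a solution $(\Psi,l\psi)$ of \eqref{adj} with $|\Psi|,r^{-2}|\psi|\le e^\phi$ at time $s'$. We must estimate it at an arbitrary point $(s,z_1)$. It suffices to do so along a subsequence of any sequence of such configurations with $\tau$ fixed, $R_0\to\infty$ and $\theta\to0$.

Divide the solution by $e^{\phi(z_1)}$, and remove $W(t,z_1)$ by a time dependent phase. Use units $r$ and $r^2$ around $(s,z_1)$, and replace $r^{-2}\psi$ by $\psi$. In these units $\beta$, $\phi'$ and $\gamma_z$ tend to zero. By the dual form of \eqref{crude}, the solution is asymptotically bounded by $Ce^{C(\tau-t)}$ on bounded sets. By \eqref{Wzz}, \eqref{coef} and $W_t=W_{zz}$, the rescaled potential satisfies
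\begin{equation}\label{resc}
|W_{zz}-\gamma\,{\rm sgn}\,l|\le o(1)|W_z|,\qquad |W_{zt}|=|W_{zzz}|\le o(1)(1+|W_z|).
\end{equation}

\emph{Case 1: the rescaled $|W_z(s,z_1)|$ tends to infinity.} By \eqref{resc}, $W_z/W_z(s,z_1)\to1$ on bounded sets. Caccioppoli's inequality bounds the $z$-derivative of the solution in $L^2_{loc}$, also up to the wall. By Lemma \ref{avg} the solution tends to zero in $L^2_{loc}$. As $|\Psi|+|\psi|$ is a subsolution of a backward heat equation with bounded coefficients, its value at $(s,z_1)$ tends to zero.

In the remaining cases the rescaled $W_z(s,z_1)$ is bounded. Then $z_1$ stays away from the wall, and by interior estimates the solutions converge locally uniformly for $0\le t\le\tau-1$. The limit is bounded, and it is bounded by $C$ at $t=\tau-1$.

\emph{Case 2: $z_1\to\infty$.} Then $\gamma\to0$, and the limit solves $L^*\Psi=0$, $L^*\psi=i\Psi$. By the maximum principle it is bounded by $C\tau$.

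\emph{Case 3: $z_1$ is bounded.} By \eqref{bg} and \eqref{Wz}, $s\le(1-\ep)t_*$ and $z_1-z_0=\zeta_\pm+o(\theta)$. If $Q=1$, the error is $O(r)$. After a translation and a further change of phase, the limit solves
\[
L^*\Psi=-4i\lambda^2\psi,\qquad L^*\psi=i\Psi,\qquad L^*=-\pd_t+H,\quad H=-\pd_Y^2+\lambda^2Y^2 .
\]
Here $\lambda^2\in i\R$, $c_\ep\le|\lambda|\le1$ and $\Re\lambda=\lim\sqrt{|Q|}\sigma(s)r^2$. The functions $\chi_\pm=i\Psi\pm2\lambda\psi$ satisfy $L^*\chi_\pm=\pm2\lambda\chi_\pm$. Mehler's formula gives
\[
\|e^{-tH}\chi-c(\chi)e^{-\lambda t}e^{-\lambda Y^2/2}\|_\infty\le C_\ep e^{-3t\Re\lambda}\|\chi\|_\infty,\qquad |c(\chi)|\le C_\ep\|\chi\|_\infty .
\]
Hence, at $t=0$,
\[
(\Psi,\psi)=c_0(-2i\lambda,1)e^{-\lambda Y^2/2}+O(C_\ep),\qquad |c_0|\le C_\ep e^{\tau\Re\lambda}.
\]

The three cases prove \eqref{step1}. For \eqref{step2}, first pass to the limit around $\zeta_+$ and around $\zeta_-$, and call the two coefficients $c_\pm$. Subtract $\sum c_\pm r^2(\Psi_\pm,l\psi_\pm)$ from the adjoint solution at time $s$. The three cases bound the difference by $C_\ep\tau$ along every sequence of points $z_1$. Pairing with $f(s)$ gives \eqref{step2}.
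\end{proof}

\subsection{Proof of Proposition \ref{lin}}

i) Choose $\tau$ with $C_\ep\tau\le e^{\ep\tau/4}$. Use \eqref{crude} on
\[
I_\ep=[0,\ep t_*]\cup[(1-\ep)t_*,(1+\ep)t_*],
\]
and iterate \eqref{step1} on the rest of $[0,2t_*]$. This gives the estimate with a prefactor depending only on $\ep$, and with
\[
\pd_t\Sigma^+=\sigma+\ep\mu\,1_{[0,2t_*]}+C\mu\,1_{I_\ep}.
\]
Since $\Sigma^+-\Sigma\le C\ep G$, it remains to take $\ep\le c\delta/\omega$ and then $\theta$ small.

ii) By i) we may assume $s\ge\frac32t_*$. Mollify $\phi$ in $z$ as before, and put
\[
m=(1+|l|/\cosh z)^{1/2},\qquad g=e^\phi(h,|l|m^{-1}q).
\]
We have $\beta^2+|\phi_t|+\phi_z^2+|\phi_{zz}|+|l\gamma|/m\le Cm$. Therefore $Lg=\pd_z(O(m^{1/2})g)+O(m)g$, and
\[
\|g(t)\|_{L^2}^2+\int_s^t\|g_z\|_{L^2}^2\le\|g(s)\|_{L^2}^2+C\int_s^t\!\!\int m|g|^2 .
\]
Let $t\le2s$. Divide $\R^+$ into $\{|\zeta|\le\sqrt s\}$, dyadic intervals up to $|\zeta|\sim1$, and intervals of length comparable to $1$. By \eqref{stable}, $|W_z|$ is comparable to a constant on each of them. The length condition in Lemma \ref{avg} fails only where $|W_z|\le C$. Summing over the intervals, we get
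\[
\int_s^t\!\!\int|W_z|^{2/3}|g|^2\le C\|g(s)\|_{L^2}^2+C\int_s^t\!\!\int m|g|^2 .
\]
Now $m\le o(1)|W_z|^{2/3}+C$, because $|l|^{1/2}\le CG^{-1/3}(|k|t_*)^{2/3}$ and $|l|\le3\theta|k|$. Gronwall's inequality gives $\|g(t)\|_{L^2}\le C\|g(s)\|_{L^2}$. After $O(\log\frac1\theta)$ such steps we obtain the $L^2$ bound on $[s,1]$ with the constant $\theta^{-C}$.

To pass from $L^1$ to $L^2$, use \eqref{crude} and Lemma \ref{par} on an initial time interval of length $|\xi|^{-1}$. To return to $L^1$, note that $|l\gamma|\le C$ for $z\ge\log|\xi|$. So the proof of \eqref{crude} gives
\[
\frac d{dt}\int e^\phi(|h|+|lq|)\le C\int e^\phi(|h|+|lq|)+|\xi|^C\int_0^{\log|\xi|}e^\phi|f| ,
\]
and the last term is controlled by the $L^2$ bound.

iii) The upper bound follows from \eqref{early} and i). For the lower bound, $\zeta_-(0)=0$ and \eqref{modes} give
\[
|X_-(0)|=r^2|l|\,|\pd_z\psi_-(0,z_0)|=\frac1{3\theta r^2}\asymp G^{-1/2}r^{-3}.
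\]
Since $\sigma r^2\ge c_\ep$ on $[0,(1-\ep)t_*]$, we can choose $\tau$ with $C_\ep\tau\le\frac18e^{\sigma\tau r^2}$ there. Take $R_0$ from Lemma \ref{step}. By \eqref{Xdot} and \eqref{early}, at $s=R_0r^2$ we have $X\ge cG^{-1/2}r^{-3}$ and
\begin{equation}\label{cone}
\|f^\xi(s)\|_0\le G^{3/4}X(s).
\end{equation}
Suppose that \eqref{cone} holds at some $s\le(1-\ep)t_*$, and let $\Delta=\Sigma(s')-\Sigma(s)=\sigma(s)\tau r^2+o(1)$. Then \eqref{Xdot}, \eqref{crude} and \eqref{step2} give
\[
X(s')\ge(1-C_{\ep,\tau}G^{-1/4})e^\Delta X(s),\qquad \|f^\xi(s')\|_0\le\big(\tfrac14G^{3/4}+2C_\ep\big)e^\Delta X(s).
\]
So \eqref{cone} holds at $s'$. After $O(G)$ steps we reach a time $t_1\in[(1-\ep)t_*,(1-\ep/2)t_*]$ with
\[
X(t_1)\ge r^{-3}e^{G-C\ep G-o(G)}\ge\theta^{-3+\delta/2}e^G .
\]
Since $X\le C_\ep\|f\|_0$ and $X\le C_\ep r^{1/2}\|(h,r^{-2}q)\|_{L^2}$, the proof is complete.\qed

\section{The nonlinear cascade}

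\subsection{Interaction of two waves}

Let $\cN_2$ be the quadratic part of $\cN$. A direct calculation shows that, if $\cL f=0$, then
\begin{equation}\label{normal}
\cN_2(f)=\cL(h^2,hq)+\mathcal S,\qquad
\mathcal S=\begin{pmatrix}(h^2)_{zz}+(\beta h^2)_z\\ \gamma h^2+2\big(h(q_z-\beta q)\big)_z-(q^2)_y\end{pmatrix}.
\end{equation}
Given $\xi\neq\xi'$, let $\cB$ be the mixed term of $\cN_2\big(e^{i\xi\cdot\bx}f^\xi+e^{-i\xi'\cdot\bx}\overline{f^{\xi'}}\big)$, without its factor $e^{i(\xi-\xi')\cdot\bx}$. The following proposition says that two dipole solutions generate a third one.

\begin{prop}\label{seed}
Let $A$ and $\omega$ be larger than a constant $C$, and let $\theta$ be small, depending on $A$ and $\omega$. Put $\vartheta=\theta^{1/A}$, $T=\vartheta^{10}$ and $E=e^{2\varrho/\vartheta+3z}$. Let $\xi\ne\xi'$ have type $1$, and suppose that $\eta=\xi-\xi'$ satisfies $|\eta|\le\vartheta^{-6}$. Let $\cL_\eta\cZ=\cB$ with $\cZ(\theta^{10})=0$. Then there is $\Gamma\in\mathbb C$ such that
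\[
\theta^Ce^{2G}\le|\Gamma|\le\theta^{-C}e^{2G},\qquad \|\cZ(T)-\Gamma f^\eta(T)\|_{\cH(E)}\le\theta^{1/4}|\Gamma| .
\]
\end{prop}

\begin{proof}
Write $f^\xi=(h,q)$ and $f^{\xi'}=(h',q')$. Let $J=[0.9t_*,2t_*]$ and $\cD=J\times\{|\zeta|\le\theta^{9/10}\}$. By \eqref{early}, Proposition \ref{lin} ii) and Lemma \ref{par}, both solutions are bounded by $\theta^{-C}$ in
\[
\cX\big(e^{-\Sigma+\varrho_\theta/\theta+3z}\big)\quad\text{on }[\theta^{10},1].
\]
Outside the interior of $\cD$ we have $\Sigma-\varrho_\theta/(2\theta)\le(1-c)G$. Hence the contribution of that region to any quadratic expression below, even with the weight $e^zE$, is at most $\theta^{c\omega-C}e^{2G}\le\theta^{10}e^{2G}$. We call such terms negligible and omit them.

(1) \emph{Size of the wave.} Let $\|\cdot\|$ denote the norm of $L^2(J\times\R^+)$, and put $\cA=\|h\|$, $\cA'=r^{-2}\|q\|$. On $J$ we have $|\beta|\le1/r$. The energy identities for $h$ and $q$ give
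\[
\|h_z\|^2\le Cr^{-2}\cA(\cA+\cA'),\qquad \|q_z\|^2\le Cr^2\cA\cA' .
\]
Pair the equation $ilq=Lh-2(\beta h)_z$ with $\bar q$, integrate by parts, and use $Lq=2\gamma h$. This gives
\[
\cA'^2\le C(\|h_z\|+\cA/r)\|q_z\|+C\cA^2\le C\cA(\cA+\cA').
\]
Thus $\cA'\le C\cA$, and
\begin{equation}\label{sizes}
\|h_z\|\le C\cA/r,\qquad \|q_z\|+\|\beta q\|\le Cr\cA=o(\theta)\cA .
\end{equation}
The function $g=(h,r^{-2}q)$ satisfies
\[
\tfrac d{dt}\|g\|_{L^2}^2+\|g_z\|_{L^2}^2\le Cr^{-2}\|g\|_{L^2}^2\quad\text{on }J.
\]
So $\|g(t_1)\|_{L^2}\le C\cA/r$. By Nash's inequality also $\|g\|+r\|g_z\|\le C\theta r^{-1/2}\sup_J\|f^\xi\|_0$. Proposition \ref{lin} iii) now yields
\begin{equation}\label{Asize}
\theta^{-5/2+2\delta}e^G\le\cA\le\theta^{-5/2-4\delta}e^G .
\end{equation}

The difference $f^\xi-f^{\xi'}$ tends to zero in $L^1$ as $t\to0$, and its image under $\cL_\xi$ is $O(|\eta|)f^{\xi'}$. Duhamel's formula, \eqref{early} and Proposition \ref{lin} give $\sup_J\|f^\xi-f^{\xi'}\|_0\le|\eta|\theta^{-1-6\delta}e^G$. The same use of the energy and Nash inequalities then shows that
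\begin{equation}\label{diff}
\|h-h'\|+r^{-2}\|q-q'\|+r^{-1}\|q_z-q_z'\|\le\theta\cA .
\end{equation}

(2) \emph{The coefficient.} Define
\[
\Gamma=-2\int_\cD\Big[V_zh\bar h'+h(\bar q_z'-\beta\bar q')+\bar h'(q_z-\beta q)\Big]dz\,dt .
\]
On $\cD\cap\{\zeta\le\theta/2\}$ we have $W_z\asymp k_*(\theta+|\zeta|)^2$ by \eqref{Wz}. Apply Lemma \ref{avg} to $h$ on intervals where $\theta+|\zeta|$ is comparable to a constant. By step (1),
\[
\int_{\cD\cap\{\zeta\le\theta/2\}}\big(1+|\zeta|/\theta\big)^{4/3}|h|^2\le C(k_*\theta^2)^{-2/3}r^{-2}\cA^2\le CG^{-1/3}\cA^2 .
\]
On the rest of $\cD$ we have $V_z\ge\theta/3$. Hence $\int_\cD V_z|h|^2\ge\theta\cA^2/4$. Together with \eqref{sizes} and \eqref{diff}, this gives $|\Gamma|\ge c\theta\cA^2$. The integral of the absolute value of the integrand is at most $C\theta^{9/10}\cA^2$. The bounds on $|\Gamma|$ follow from \eqref{Asize}.

(3) \emph{Shape of the response.} Fix $t'\in[T/2,T]$. Let $(\Psi,\Phi)$ solve \eqref{adj} at the frequency $\eta=(\eta_1,\eta_2)$, with $|\Psi|,|\Phi|\le E$ at time $t'$. By the dual form of \eqref{crude}, $|\Psi|+|\Phi|\le\vartheta^{-C}E$ on $(0,t']$. Put
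\[
\Upsilon=-(\Psi_z+V_z\Phi)/U_z .
\]
Then $L^*\Psi=2U_{zz}\Upsilon+2V_{zz}\Phi$. Differentiating this in $z$ and using \eqref{shear}, we find
\[
L^*\Upsilon=i\eta_1\Psi,\qquad L^*\Phi=i\eta_2\Psi,\qquad \Upsilon|_{z=0}=\Phi|_{z=0}=0 .
\]
These equations have no singularity at $t=0$. At $t=T/4$ the gradient estimate for $\Psi$ gives $|\Upsilon|\le\vartheta^{-C}e^zE$. By the standard estimates for the heat equation, on $[0,T/8]$ the functions $\Upsilon_z,\Phi_z$ and the local parabolic $C^{1/2}$ seminorm of $\Phi_z$ are bounded by $\vartheta^{-C}e^zE$.

Now $\int\cZ(t')\cdot(\Psi,\Phi)(t')=\iint\cB\cdot(\Psi,\Phi)$. By \eqref{normal} we may replace $\cB$ by the mixed term of $\mathcal S$, since the terms at the two ends of the time interval are negligible. Using $(h^2)_z+\beta h^2=(U_zh^2)_z/U_z$ and $\gamma=U_z(V_z/U_z)_z$, we get
\[
\int\mathcal S\cdot(\Psi,\Phi)\,dz=-\int\Big[U_zh^2\,\Upsilon_z+\big(V_zh^2+2h(q_z-\beta q)\big)\Phi_z+(q^2)_y\Phi\Big]dz .
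\]
Take the mixed term. Only $\cD$ contributes. There $E\le C$, $U_z\le C\theta^{9/5}$ and $|\Phi_z-\Phi_z(0,z_0)|\le\vartheta^{-C}\theta^{9/20}$. Therefore
\[
\Big|\int\cZ(t')\cdot(\Psi,\Phi)(t')-\Gamma\Phi_z(0,z_0)\Big|\le\vartheta^{-C}\theta^{27/20}\cA^2\le\vartheta^{-C}\theta^{7/20}|\Gamma| .
\]
By \eqref{dual} this is a bound for $\|E(\cZ-\Gamma f^\eta)(t')\|_{L^1}$. The source $\cB$ is negligible on $[T/2,T]$, so Lemma \ref{par} gives the same bound in $\cH(E)$ at time $T$, with a larger $C$. This proves the proposition when $A$ is large.
\end{proof}

\subsection{Construction of approximate solutions}

We choose a large $A$, then a large $\omega_1\ge40A^2$, and then a small $\theta_0$. Let $\theta_{n+1}=\theta_n^A$. For each $\omega$, Propositions \ref{lin} and \ref{seed} and the inequality $G\le\theta^{-\delta}$ hold for $\theta$ below some threshold. Since $\theta_n\to0$, we can choose $\omega_{n+1}\in\{\omega_n,\omega_n+1\}$ so that
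\[
\omega_n\to\infty
\]
and $\theta_n$ is below the threshold of $\omega_n$ for all $n\ge1$. The subscript $n$ refers to the parameters $(\theta_n,\omega_n)$.

Let $\xi_n=(k_n,l_n)$ be a point of the dual lattice of $\T^2$ nearest to $\xi_*$. Then $\sum_{j\le n}|\xi_j|\le\theta_n^{-6}$. Put
\begin{gather*}
T_n=\theta_{n-1}^{10},\qquad I_n=[T_{n+1},T_n],\qquad M_n=\theta_n^{-\sqrt A},\\
b_1=\frac{G_1}{2A},\qquad b_{n+1}=\frac{b_n+G_n}2,\qquad \ve_n=e^{-b_n/10}.
\end{gather*}
By induction $G_n/(4A)\le b_n\le G_n/A$. Hence
\begin{equation}\label{eps}
\ve_n\le\theta_n^{\omega_n/(40A)}\le\theta_{n+1},\qquad \ve_{n+1}^{1/2}\le\ve_n^3 .
\end{equation}
Since $A$ is large, each of the factors $M_n^C$ below is at most $\theta_{n+1}^{-\delta}$. The $n$-th generation of waves lives on $I_n$, and its largest size is about $e^{-b_n}$.

On $I_n$ we label the modes by $m\in\mathbb Z^n$, and put
\[
\xi(m)=\sum_jm_j\xi_j,\qquad Q(m)=m_n,\qquad \nu(m)=|m_1|+\sum_{j=2}^n|m_j-m_{j-1}| .
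\]
Thus $\nu$ is the $\ell^1$ norm in the basis $\be^n_j=(0,\dots,0,1,\dots,1)$, where the first $1$ is in position $j$. We have
\begin{equation}\label{comb}
\begin{gathered}
|Q|\le\nu,\qquad |\xi(m)-Q\xi_n|\le\nu\theta_{n-1}^{-6},\\
\nu(m',0)=\nu(m')+|Q(m')|,\qquad \be^n_j-\be^n_n=(\be_j^{n-1},0).
\end{gathered}
\end{equation}
The $n$ waves of the $n$-th generation have the frequencies $\xi(\be_j^n)$, all of type $1$. By the last identity, their differences include the $n-1$ frequencies of generation $n-1$.

For $j<n$ let $\Gamma^n_j$ be given by Proposition \ref{seed} for $\xi=\xi(\be_j^n)$ and $\xi'=\xi_n$. Define the amplitudes by
\begin{equation}\label{amp}
\alpha^n_n=e^{-b_n-G_n},\qquad \alpha^n_j\alpha^n_n\Gamma^n_j=\alpha_j^{n-1}\quad(j<n).
\end{equation}
The numbers $c_j^n=\alpha_j^ne^{b_n+G_n}$ satisfy $c_n^n=1$ and $c^n_j=c_j^{n-1}e^{2G_n}/\Gamma_j^n$. Since $\prod_{j\le n}\theta_j\ge\theta_n^2$, it follows that $\theta_n^C\le|c_j^n|\le\theta_n^{-C}$.

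On $I_n$ we solve the finite system
\begin{equation}\label{gal}
\cL_{\xi(m)}f_m=\cN(f)_m\quad\text{for }\nu(m)\le M_n,\qquad f_m=0\quad\text{for }\nu(m)>M_n .
\end{equation}
Here products are convolutions in $m$, and $f_{-m}=\overline{f_m}$. We use the weights
\begin{equation}\label{E}
\begin{split}
\log E^n_m={}&\sqrt{|Q|}\big(\Sigma_n^+(1)-\Sigma_n^+(t)\big)+\nu\Big(0.9\,b_n-\frac t{T_n}\Big)\\
&+|Q|^{1/4}\frac{\varrho_{\theta_n}}{\theta_n}+2\nu^{1/4}\frac{\varrho}{\theta_{n-1}}+3z .
\end{split}
\end{equation}
They satisfy $E^n_{m+m'}\le E^n_mE^n_{m'}$. We call data for \eqref{gal} at time $T_{n+1}$ \emph{prepared} if
\begin{equation}\label{prep}
\sum_{j=1}^n\big\|f_{\be_j^n}-\alpha_j^nf^{\xi(\be^n_j)}\big\|_{\cH(E^n_{\be_j^n})}\le\theta_{n+1}^{1/5}\ve_n,\qquad
\sum_{\nu(m)\ne1}\|f_m\|_{\cH(E^n_m)}\le\ve_n^3 .
\end{equation}

\begin{prop}\label{casc}
For prepared data, \eqref{gal} has a solution on $I_n$ with
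\begin{equation}\label{bound}
\sum_m\|f_m\|_{\cX(E^n_m)}+\sum_m\|\cN(f)_m\|_{\cY(E^n_m)}\le\ve_n^{1/2}.
\end{equation}
If $n\ge2$, the functions $f_{(m',0)}(T_n)$ with $\nu(m')\le M_{n-1}$ are prepared data on $I_{n-1}$.
\end{prop}

\begin{proof}
We first show that, for $\nu(m)\le M_n$,
\begin{equation}\label{linE}
\|f\|_{\cX(E^n_m)}\le M_n^C\big(\|f(T_{n+1})\|_{\cH(E^n_m)}+\|\cL_{\xi(m)}f\|_{\cY(E^n_m)}\big).
\end{equation}
By Lemma \ref{par} it suffices to bound $\|E^n_mf\|_{L^1}$. If $Q\ne0$ and $\nu\le|Q|\theta_n^{-3}$, then $\xi(m)$ has type $Q$ and $2\nu^{1/4}/\theta_{n-1}\le|Q|^{1/4}/\theta_n$, so Proposition \ref{lin} ii) applies. Otherwise $|Q|\le\theta_n^3\nu$. Then the rate in \eqref{crude}, and the time derivative of $|Q|^{1/4}\varrho_{\theta_n}/\theta_n$, add up to at most $C+C\nu\theta_{n-1}^{-3}\le C+\nu/T_n$. This is compensated by the term $-\nu t/T_n$ in \eqref{E}, and \eqref{linE} follows.

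Since the weights are submultiplicative, the quadratic and cubic parts of $\cN$ are bounded from $\ell^1_m\cX(E^n_m)$ to $\ell^1_m\cY(E^n_m)$, with norms at most $M_n^C$. Prepared data have norm at most $M_n^C\ve_n$. By \eqref{eps}, the contraction principle gives a solution of norm at most $M_n^C\ve_n$, which proves \eqref{bound}.

Now let $\nu(m')\ne1$, and write $\nu',Q'$ for $\nu(m'),Q(m')$. We claim that $E^{n-1}_{m'}\le E^n_{(m',0)}$ at time $T_n$. This is clear for $m'=0$, and for the terms of \eqref{E} that depend on $z$. If $\nu'\ge2$, then $\nu'+|Q'|\ge2\sqrt{2|Q'|}$. Since $b_n\ge G_{n-1}/2$,
\[
1.01\sqrt{|Q'|}\,G_{n-1}+0.9\,b_{n-1}\nu'\le0.4\,G_{n-1}(\nu'+|Q'|)\le(0.9\,b_n-1)\,\nu(m',0).
\]
This proves the claim. With \eqref{bound} and \eqref{eps} it gives the second condition in \eqref{prep}.

For the first condition let $m=\be_j^n-\be_n^n$. This is the only way to write $m$ as a sum of two vectors with $\nu=1$. So the second Picard iterate and \eqref{prep} give
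\[
\|f_m-\alpha_j^n\alpha_n^n\cZ\|_{\cX(E_m^n)}\le M_n^C\big(\theta_{n+1}^{1/5}\ve_n^2+\ve_n^3\big),
\]
with $\cZ$ as in Proposition \ref{seed}. We have $E_m^n\ge e^{1.8b_n-2}E$ and $|\alpha_j^{n-1}|\ge\theta_{n-1}^Ce^{-2b_n}$. Hence Proposition \ref{seed} and \eqref{amp} yield
\[
\big\|\big(f_m-\alpha_j^{n-1}f^{\xi(m)}\big)(T_n)\big\|_{\cH(E)}\le2\theta_n^{1/4}|\alpha_j^{n-1}| .
\]
Finally $|\alpha_j^{n-1}|E^{n-1}_{\be_j^{n-1}}\le\theta_{n-1}^{-C}\ve_{n-1}E$ at time $T_n$. Summing over $j$ gives the first condition in \eqref{prep}.
\end{proof}

Fix $N$. Start at time $T_{N+1}$ with the data for which both sums in \eqref{prep} vanish, and apply Proposition \ref{casc} on $I_N,\dots,I_1$. We obtain a real function
\[
f^a=\sum_me^{i\xi(m)\cdot\bx}f_m\qquad\text{on }[T_{N+1},T_1].
\]
It fails to solve \eqref{cr} in two ways. On $I_n$, the terms $\cN(f)_m$ with $\nu(m)>M_n$ are omitted. At $T_{n+1}$, the modes of $I_{n+1}$ with $Q\ne0$ are discarded, and so are the modes $(m',0)$ with $\nu(m')>M_n$.

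\section{Proof of the main results}

\subsection{A weight adapted to the cascade}

The discarded modes are not small enough to be corrected in the Gevrey class $2$. However, they point in directions which have become stable. We therefore use a Gevrey $2$ weight which is lowered near these frequencies. Let $K_n=M_n^{1/2}$, and define $\sw=\sw_n$ by
\[
\sw_n(\xi)^2=K_n^2+\min\Big\{\Big|\xi-\sum_{j>n}Q_j\xi_j\Big|+\Big(\sum_{j>n}\big(|Q_j|^{1/4}\theta_j^{-1}+|Q_j|\big)\Big)^2\Big\}.
\]
The minimum is over finitely supported integer sequences $(Q_j)_{j>n}$. Clearly $\sw_n$ is even and $K_n\le\sw_n\le\sw_{n+1}$.

\begin{lemma}\label{weight}
We have $\sw(\xi)\ge c|\xi|^{1/7}$ and
\begin{equation}\label{wlip}
|\sw(\xi)-\sw(\xi')|\le\min\big\{\sw(\xi-\xi'),\ |\xi-\xi'|/\sw(\xi')\big\}.
\end{equation}
If $|l|>4\sw(\xi)^2$, then $\xi$ lies in $S=\{|l|\le10\theta_{n+1}|k|\}$, and $|l|/\sw(\xi)\le|k|^{13/20}$.
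\end{lemma}

\begin{proof}
The function $\sw$ is subadditive by Minkowski's inequality, and $\sw^2$ is $1$-Lipschitz. This gives \eqref{wlip}. If the minimizing sequence is zero, then $|\xi|\le\sw^2$ and there is nothing more to prove.

Otherwise let $j$ be its largest index with $Q_j\ne0$. Then $\sw\ge1/\theta_j$, and
\[
|\xi-Q_j\xi_j|\le\sw^2+\sw\theta_{j-1}^{-6}\le2\sw^2 .
\]
Hence $|\xi|\le3\sw^7$. If $|l|>4\sw^2$, then $|l|\le2|Q_jl_j|$ and $|k|\ge|Q_j|k_j/2$, so $\xi\in S$. Moreover $\sw\ge(|Q_j|^{1/4}/\theta_j)^{4/5}|Q_j|^{1/5}$. By \eqref{param} and $G_j\le\theta_j^{-\delta}$,
\[
|l|/\sw\le2|Q_j|^{3/5}|l_j|\theta_j^{4/5}\le(|Q_j|\theta_j^{-5})^{13/20}\le|k|^{13/20}.\qedhere
\]
\end{proof}

Let $\Lambda$ be a large constant, to be fixed below, and let $\rho(t)=\frac14-\Lambda t$. We have $\rho\ge\frac18$ on $[0,T_1]$ if $\theta_0$ is small. On $I_n$ we use the multiplier
\[
\sm(t,\xi)=\br\xi^{10}e^{\rho(t)\sw_n(\xi)} .
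\]
Every mode omitted on $I_n$ or discarded at $T_{n+1}$ satisfies, with its own weight $E_m$,
\begin{equation}\label{defect}
\br{\xi(m)}\,\sm(t,\xi(m))\,e^{3z}\le e^{-M_n}E_m .
\end{equation}
Indeed, for the modes removed because $\nu>M_n$, we have $\sw_n\le K_n+(\nu\theta_n^{-6})^{1/2}\le2\nu$ and $E_m\ge e^{0.8b_n\nu+3z}$. For a mode of $I_{n+1}$ with $Q\ne0$, \eqref{comb} gives
\[
\sw_n\le K_n+|Q|^{1/4}\theta_{n+1}^{-1}+|Q|+(\nu\theta_n^{-6})^{1/2},
\]
while $\log E_m\ge|Q|^{1/4}\theta_{n+1}^{-1}+0.8b_{n+1}\nu+3z$, because $\varrho_{\theta_{n+1}}\equiv1$ at time $T_{n+1}$. As $\rho\le\frac14$, \eqref{defect} follows in both cases.

\subsection{The remainder}

Let $\Pi_\Xi$ be the projection onto the frequencies $|\xi|\le\Xi$. On each $I_n$ we solve for $R=(R_1,R_2)=\Pi_\Xi R$ the equation
\begin{equation}\label{rem}
\cL R=\Pi_\Xi\big(\cN(f^a+R)-\cL f^a\big),\qquad R(T_{N+1})=0 .
\end{equation}
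At each time $T_{n+1}$ with $n<N$, we add to $R$ the projection of the discarded modes. Thus $\Pi_\Xi f^a+R$ is continuous in time. With $D=-i\nabla_\bx$, put
\[
g=\sm(t,D)\big(\cosh(2z)R_1,\ \cosh(\tfrac52z)\br{D_y}^{1/2}R_2\big),\qquad \tilde g=\br D^{-2}\sm(t,D)\cosh(2z)R .
\]
We write $\ell^2\cX$ and $\ell^2\cH$ for the square sums over Fourier coefficients.

\begin{prop}\label{remprop}
For all $N$ and $\Xi$, the solution $R$ exists on $[T_{N+1},T_1]$, and on each $I_n$
\begin{equation}\label{Rbound}
\sup_t\|g\|_{L^2}+\|\tilde g\|_{\ell^2\cX}\le e^{-K_n}.
\end{equation}
\end{prop}

\begin{proof}
The problem \eqref{rem} is a finite parabolic system in $(t,z)$. By maximal regularity for the heat equation, it is locally solvable in $\cX$ as long as $R$ is small in $\ell^1\cH$. So it suffices to prove the estimate. We use downward induction on $n$. By \eqref{defect}, \eqref{bound} and $\sw_n\le\sw_{n+1}$, we have
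\begin{equation}\label{Rdata}
\|g\|_{L^2}+\|\tilde g\|_{\ell^2\cH}\le Ce^{-M_n}\qquad\text{at }t=T_{n+1}.
\end{equation}
Write $T=T_{n+1}$, and note that $K_n\ge T^{-200}$. We work on an interval $[T,t']\subset I_n$ on which $\|\tilde g\|_{\ell^2\cX}\le\ve_n^{1/2}$. Unmarked norms are $L^2$ norms in all variables. By \eqref{bound} and \eqref{eps},
\begin{equation}\label{small}
\sum_m\br{\xi(m)}^{20}e^{|\xi(m)|/K_n}\|\cosh(2z)f_m\|_\cX+\sum_\xi\br\xi^6\|e^{\rho\sw}\cosh(2z)\hat R(\xi)\|_\cX\le T^3 .
\end{equation}

(1) \emph{The equation for $g$.} Let $v=V+q^a+R_2$, and
\[
\bb(z,\xi)=\sw+e^{-z}\br l/\sw\ \ge\ 2(e^{-z}\br l)^{1/2}.
\]
We claim that
\begin{gather}
g_t+\Pi_\Xi(U\pd_x+v\pd_y)g+\Lambda\sw g-g_{zz}=\pd_zF_1+\bb^{1/2}F_2,\label{geq}\\
\|F_1\|+\|F_2\|\le\tfrac1{10}\|g_z\|+C\|\bb^{1/2}g\|+e^{-M_n},\label{Fbound}
\end{gather}
and that the first component of $F_1$ vanishes at $z=0$.

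The omitted terms are bounded by \eqref{defect}. The linear couplings $\pd_yR_2$ and $2\gamma R_1$ have symbols $O((e^{-z}\br l)^{1/2})$ when expressed through $g$. The term $2(\beta R_1)_z$ and the commutators with the weights in $z$ are admissible because $1+\beta^2\le\sw$.

Each term of $\cN(f^a+R)-\cN(f^a)$ is a product with at least one factor from $R$. First write
\[
(2h+h^2)h_{zz}=\pd_z\big((2h+h^2)h_z\big)-2(1+h)h_z^2 .
\]
Expand in Fourier series. Call principal the factor from $R$ with the largest frequency $\xi'=(k',l')$, and let $\xi$ be the total frequency. By \eqref{wlip}, replacing $\xi$ by $\xi'$ in $\sm$, $\br l^{1/2}$ and $\bb^{1/2}$ costs only weights on the other factors, and these are covered by \eqref{small}. We bound the other factors in $L^\infty_{t,z}$. This is possible because \eqref{small} controls $e^{2z}(h,h_z,q,q_z,q_{zz})$. If the principal factor is $\pd_z^2R_2$, we move one derivative outside the product. By Young's inequality for convolutions, the terms then contribute at most $CT(\|g_z\|+\|g\|)$ to \eqref{Fbound}, with three exceptions.
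\begin{itemize}
\item The term $hq_y$ with principal factor $R_2$ loses $\br l^{1/2}$.
\item So do the terms of the second equation with principal factor $R_1$. In both cases there is a spare factor $e^{-z}$ and no $z$-derivative on the principal factor, so the loss is at most $\bb$.
\item The transport term $(q^a+R_2)\pd_yR$, with $\pd_yR$ principal, is kept on the left of \eqref{geq}. Only its commutator with the multiplier remains. For $\tilde\sm=\sm$ and $\tilde\sm=\br l^{1/2}\sm$, \eqref{wlip} gives
\[
|l'|\,|\log\tilde\sm(\xi)-\log\tilde\sm(\xi')|\le C\br{\xi-\xi'}^2\big(1+|l'|/\sw(\xi')\big).
\]
Since the coefficient decays like $e^{-2z}$, this loss is also at most $C\bb$.
\end{itemize}
This proves the claim. Let
\[
\mathcal I=\sup_t\|g\|_{L^2}^2+\|g_z\|^2+\Lambda\|\sw^{1/2}g\|^2 .
\]
The energy estimate for \eqref{geq} gives, with $C$ independent of $\Lambda$,
\begin{equation}\label{energy}
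\mathcal I\le C\|\bb^{1/2}g\|^2+Ce^{-2M_n}.
\end{equation}

(2) \emph{Dissipation in the stable cone.} As $g$ is real, it suffices to consider $k>0$. For dyadic $\lambda$ let $P_\lambda$ have the symbol $\chi_1(k/\lambda)\chi_2(l/(\theta_{n+1}\lambda))$. Here $\chi_1\in C_c^\infty(0,\infty)$ and $\chi_2\in C_c^\infty(\R)$ are fixed, and the symbol equals $1$ on $S\cap\{\lambda\le k\le2\lambda\}$. On its support, $|l|$ is at most a constant times the scale on which the symbol varies. Hence $\sum_\lambda\|[P_\lambda,v\pd_y]g\|^2\le C\|g\|^2$.

Let $\Pi$ project onto the frequencies of this support with $|\xi|\le\Xi$, and let
\[
\mathsf W=\Pi\big(UD_x+\tfrac12(vD_y+D_yv)\big)\Pi .
\]
We have $|v_z|\le Ce^{-z}$ and $\theta_{n+1}\le T^2$. So \eqref{bg} gives
\[
cT\lambda e^{-z}\le\pd_z\mathsf W\le C\lambda e^{-z}
\]
on the range of $\Pi$. Apply Lemma \ref{avg} to $P_\lambda g$ on each interval $j\le z\le j+1$, with $\kappa=C/T$ and $\mathsf A=\bb(j,D)^{1/2}$. Its length condition fails only if $\lambda e^{-j}\le C/T\le\sw$. Summing over $j$ and $\lambda$, we obtain
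\begin{equation}\label{hypo}
\|1_S(|k|e^{-z})^{1/3}g\|^2\le CT^{-3}\big(\mathcal I+\Lambda\|\bb^{1/2}g\|^2+e^{-2M_n}\big).
\end{equation}
By Lemma \ref{weight} and the inequality $s^{13/20}\le T^4s^{2/3}+T^{-156}$,
\[
\bb\le C\sw+T^4\,1_S(|k|e^{-z})^{2/3}.
\]
Therefore
\[
\|\bb^{1/2}g\|^2\le C\Lambda^{-1}\mathcal I+CT\big(\mathcal I+\Lambda\|\bb^{1/2}g\|^2+e^{-2M_n}\big).
\]
Fix $\Lambda$ large. As $T$ is small, \eqref{energy} now gives $\mathcal I\le Ce^{-2M_n}$.

(3) \emph{Normal derivatives.} Apply maximal regularity for $\pd_t+\Lambda\sw-\pd_z^2$ to each Fourier coefficient of $\tilde g$, and regard all other terms as sources in $\cY$. By \eqref{small} and \eqref{wlip}, the nonlinear terms with no tangential derivative on the principal factor are bounded by $CT\|\tilde g\|_{\ell^2\cX}$. The omitted terms are bounded by \eqref{defect}. The remaining terms, linear or not, are bounded by the $\ell^2$ sum of
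\[
C\br\xi\|\tilde g\|_{L^2_t(H^1\times H^2)}+T^{-C}\|\tilde g\|_{L^2_t(H^2\times H^3)} .
\]
By interpolation, this is at most a small multiple of $\|\tilde g\|_{L^2_t(H^3\times H^4)}$ plus $T^{-C}\br\xi^2\|\tilde g\|_{L^2_{t,z}}$. Hence \eqref{Rdata} and step (2) give
\[
\|\tilde g\|_{\ell^2\cX}\le Ce^{-M_n}+T^{-C}\|g\|\le T^{-C}e^{-M_n}.
\]
This improves the assumed bound. So we may take $t'=T_n$, and \eqref{Rbound} follows.
\end{proof}

\subsection{Proof of Theorem \ref{thm1}}

By \eqref{bound}, \eqref{Rbound} and $\sw\ge c|\xi|^{1/7}$, for every $p$ we have on $I_n$
\begin{equation}\label{final}
\|\br D^p\cosh(2z)(f^a+R)\|_{\ell^2\cX}\le C_p\big(\theta_n^{-6p}\ve_n^{1/2}+e^{-K_n}\big),
\end{equation}
uniformly in $\Xi$ and $N\ge n$. The equations bound the time derivatives in $\cY$. Let $\Xi\to\infty$ and then $N\to\infty$ along subsequences. By the Aubin--Lions lemma, the limit $f$ is a real solution of \eqref{cr} on $(0,T_1]$. It is continuous across the times $T_n$ and satisfies \eqref{final}.

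On $I_n$ we have $t\ge\theta_n^{10}$. Since $\omega_n\to\infty$, \eqref{eps} shows that the right side of \eqref{final} is $O(t^{p'})$ for every $p'$. The tangential derivatives of $f$ are H\"older continuous in $(t,z)$, and \eqref{cr} is uniformly parabolic in these two variables. Repeated use of the Schauder estimates, with Neumann and Dirichlet conditions, shows that $f$ is smooth for $t>0$, $z\ge0$, and that $|\pd^\kappa f|\le C_\kappa t^{-C_\kappa}$. Interpolation with $|f|\le C_pt^pe^{-2z}$ gives
\[
|\pd^\kappa f|\le C_{\kappa,p}\,t^pe^{-z}\qquad\text{for all }\kappa,p .
\]
Thus \eqref{back} defines a solution of \eqref{pr} which is smooth up to $t=0$ and satisfies \eqref{flat}.

It remains to prove ii). Consider the Fourier coefficient of $f^a+R$ at the frequency $\xi_n$ and the time $T_{n+1}$. By Proposition \ref{lin} i) and iii),
\[
\|\alpha_n^nf^{\xi_n}(T_{n+1})\|_{L^1}\ge\theta_n^Ce^{-b_n-G_n}.
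\]
If $\xi(m)=\xi_n$, then $Q\ne0$ or $\nu\ge\theta_n^{-3}$. In both cases $E^n_m\ge e^{G_n+0.9b_n-2}$ at this time. By \eqref{prep} and \eqref{Rbound}, the coefficient differs from $\alpha_n^nf^{\xi_n}$ in $L^1$ by at most
\[
C\theta_{n+1}^{1/5}e^{-b_n-G_n}+Ce^{-K_n},
\]
which is less than half of the lower bound. This persists in the limit, so $f(T_{n+1})$ depends on $\bx$. For $t>0$ we have $U_z>0$. So if $(u,v)(t)$ were independent of $\bx$, the same would hold for $Z$, $h$ and $q$. Hence $(u,v)(T_{n+1})$ depends on $\bx$ for every $n$.\qed

\subsection{Proof of Theorem \ref{thm2}}

Let $\alpha=1$. Let $\Theta(t,z)$ be the heat evolution of $1/\cosh z$ on $\R$. For $t\le1$ we have $\Theta\asymp e^{-|z|}$, and the $z$-derivatives of $\log\Theta$ are bounded. Fix a small $t_0>0$, let $\mathcal G(t,z)$ be the heat kernel at time $t+t_0$, and put $\mathcal G_1(t,z)=\mathcal G(t,z-1)+\mathcal G(t,z+1)$.

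At $t=t_0$ the function $\log(\mathcal G_1/\Theta)$ has negative second derivative on $[\frac12,\infty)$. Its maximum over $[0,\infty)$ is attained at a single point $z_0$ near $1$. Also $\pd_z\log(\mathcal G/\Theta)<0$ at $(t_0,z_0)$. Define a shear flow by
\[
U_z=\Theta-c_1\mathcal G_1,\qquad V_z=\Theta-c_2\mathcal G,
\]
where $c_1,c_2$ are chosen so that both vanish at $(t_0,z_0)$. Then $(U,V)(t_0)$ satisfies (H1) and (H2).

The map $(t,z)\mapsto(U_z,V_z)$ has Jacobian $U_{zzz}V_{zz}\ne0$ at $(t_0,z_0)$. Let $(\tilde U,\tilde V)$ be a shear flow with nearby initial data. By parabolic smoothing and the implicit function theorem, $(\tilde U_z,\tilde V_z)$ vanishes at a nearby point $(\tilde t_0,\tilde z_0)$. Choose the small number $c_3$ so that $(\tilde U-c_3\tilde V)_{zz}=0$ there. Then $(\tilde U-c_3\tilde V,\tilde V)(\tilde t_0)$ satisfies (H1) and (H2). After a linear change of the horizontal variables, Theorem \ref{thm1} applies from the time $\tilde t_0$. By \eqref{flat}, the new solution joins the shear flow smoothly.\qed

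\section{Appendix}

\begin{proof}[\bf Proof of Lemma \ref{par}]
Reflecting $h$ evenly and $q$ oddly gives the maximal regularity estimate
\[
\|f\|_\cX\le C\big(\|f(t_0)\|_\cH+\|f_t-f_{zz}\|_\cY\big).
\]
Replace $\phi$ by the mollification in $z$, at scale $1/M$, of its even extension. This changes $E$ by a bounded factor. Then $Ef$ satisfies the same boundary conditions as $f$. It solves the heat equation with source $E\cL_\xi f$, plus terms of order at most one in $Ef$. The coefficients of these terms, and their first two $z$-derivatives, are $O(M^C)$ by \eqref{coef}. The second component of the source vanishes at $z=0$, because $\gamma$, $\phi_z$ and $q$ do. The lower order terms are absorbed by the Gagliardo--Nirenberg inequality between $H^3\times H^4$ and $L^1$. For the last statement, apply the same argument to $\chi(t)^{10}Ef$, where $\chi(t)=\min\{1,M(t-t_0)\}$.
\end{proof}

\begin{proof}[\bf Proof of Lemma \ref{avg}]
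By parabolic scaling we may assume that $\lambda=1$ and $D=(0,\ell)$ with $\ell\ge10$. Fix $0\le\varphi\in C_c^\infty(0,1)$ with integral $1$, and let
\[
\mathsf Sg(z)=\int\varphi(s)g(z+s)\,ds .
\]
Take $0\le\chi\in C_c^\infty(0,\ell-1)$, equal to $1$ on $(1,\ell-2)$ and with $\|\chi\|_{C^1}\le C$. We differentiate $\Im\int\chi\br{g,\mathsf Sg}\,dz$ in time. The terms containing $\mathsf W$ give
\begin{multline*}
\Re\iint\chi(z)\varphi(s)\big\langle(\mathsf W(z+s)-\mathsf W(z))g(z),g(z+s)\big\rangle\,ds\,dz\\
\ge c\int\chi|g|^2dz-C\kappa\|g\|_{L^2(D)}\|g_z\|_{L^2(D)} .
\end{multline*}
The operators $\pd_z\mathsf S$ and $\mathsf S\pd_z$ are bounded, and $\mathsf S$ commutes with $\mathsf A$. So after integration in time, the sources contribute at most $C\|F_1\|\|g\|+C\|\mathsf Ag\|\|F_2\|$. By Poincar\'e's inequality near the ends of $D$,
\[
\|g\|^2\le C\iint\chi|g|^2+C\|g_z\|^2 .
\]
These estimates and Young's inequality prove the lemma. If $\pd_z\mathsf W$ is negative, change the sign of the functional.
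\end{proof}

\end{document}
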